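\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{prpstn}[thrm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Hs}{\mathbb H}
\newcommand{\En}{\mathcal E}
\newcommand{\ws}{w_\ast}
\newcommand{\sn}[1]{\Vert #1\Vert_\infty}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\title{\textbf{\scshape Exact sup-norm contraction and credible bands\\
for Gaussian process posteriors\\ using strongly localized kernels}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the sup-norm contraction rate of Gaussian process posteriors in
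density estimation and in generalized regression with random design, including
classification. We work with a class of priors that we call strongly localized.
It contains Brownian motion and its integrals, periodic and Neumann Mat\'ern
fields, and Gaussian wavelet series. In every dimension and for every continuous
truth, the exact rate is the sum of the bias and the stochastic error of the
conjugate white noise model. After rescaling the prior, this gives the minimax
rate on H\"older classes, with no lower bound on the smoothness. In particular,
the polynomial loss in the bounds of Gin\'e and Nickl is not a feature of these
priors. We also couple the posterior with a Gaussian measure, with an error of
smaller order, and deduce that credible bands need no inflation when the prior
undersmooths.
\end{abstract}

\noindent\textit{Key words and phrases---} Bayesian nonparametrics, Gaussian
process, supremum norm, density estimation, classification, credible band,
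log-concave measure.

\tableofcontents

\section*{Introduction}

This paper studies, in the supremum norm, posterior distributions built on a
Gaussian process prior when the likelihood is not conjugate to the prior. The
basic examples are density estimation with a logistic Gaussian process
\cite{Lenk} and Gaussian process classification. We ask at which rate the
posterior contracts uniformly around the truth, and whether its credible bands
are confidence bands.

For the Hellinger and $L_2$ distances the first question is well understood.
Van der Vaart and van Zanten \cite{VZ} showed that a Gaussian prior of regularity
$\alpha$ gives the minimax rate $n^{-\alpha/(2\alpha+d)}$ when the truth has the
same regularity, and Castillo \cite{C08} gave lower bounds.

Much less is known in sup-norm. Gin\'e and Nickl \cite{GN11} treated density
estimation on $[0,1]$ in all $L_r$ norms, for Gaussian process priors among
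others. Their rates are optimal for $r\le2$, but for $r=\infty$ they obtain
$n^{-(\alpha-1/2)/(2\alpha+1)}$ up to logarithms. This is polynomially too slow,
and it is void for Brownian motion. They showed that there is no such loss in a
conjugate Gaussian model, which raised the question of whether the loss is real
otherwise. Hoffmann, Rousseau and Schmidt-Hieber \cite{HRS} explained why the
usual testing approach is ill suited to the sup-norm.

Optimal rates have since been obtained for two kinds of procedures. The first
are conjugate: Gaussian regression \cite{YG,YBP} and P\'olya trees \cite{C17}.
The second use priors with independent wavelet coefficients. Castillo \cite{C14}
proved the minimax rate for truncated wavelet priors on a univariate log-density
of smoothness larger than one. Naulet \cite{Nau} gave a general result for such
coefficientwise priors and proved adaptation for spike-and-slab priors, with an
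extra logarithmic factor at low smoothness. These two papers are the closest to
ours. To our knowledge, the optimal rate was not known in density estimation or
classification for Brownian motion, its integrals or Mat\'ern fields, at any
smoothness. Similarly, the coverage results that we know for the usual Gaussian
process intervals and bands rely on conjugacy \cite{SV,YG,YBP}. The bands of
Castillo and Nickl \cite{CN} do not, but they are built from a multiscale norm.

Our starting point lies outside Bayesian statistics. In their work on model
selection, Navarro and Saumard \cite[Section 5]{NS} bound the sup-norm error of a
least-squares estimator on a \emph{strongly localized basis}, for dimensions
almost as large as $n$. They show that the normal equations are a small
perturbation of the identity in a norm adapted to the basis, and they compare
the criterion inside and outside a sup-norm ball. We carry both steps over from
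a minimizer to a posterior distribution. Our contributions are the following.

\begin{itemize}
\item We introduce \emph{strongly localized priors}, defined by a property of
the conjugate white noise model only, and we check it for three classical
families.
\item For these priors we prove matching upper and lower bounds on the sup-norm
contraction rate, at every continuous truth. This answers the question above:
there is no polynomial loss, and a rescaling removes the logarithmic one.
\item We couple the posterior with a Gaussian measure, with a sup-norm error of
order the square of the rate, plus $n^{-1/2}$ for densities. The effective
dimension may be as large as $n^{1-a}$ for any $a>0$. Approximations in total
variation, such as \cite{Kat}, ask for its square to be small compared to $n$.
\item We prove that the usual credible band has at least its nominal coverage
asymptotically, when the prior undersmooths.
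\end{itemize}

We borrow several other devices. Freezing the coefficient in an equivalent
kernel comes from spline smoothing \cite{Sil,EL}, and exponential weights from
elliptic theory \cite{Agm}. The normalizing constant of a density is removed by
the Poisson transform, see \cite{BC}. Modifying a likelihood outside a
neighbourhood of the truth is used by Nickl and Wang \cite{NW}, and
preconditioned Langevin dynamics are studied in \cite{HSV}. The dilation
inequality for log-concave measures is due to Lov\'asz and Simonovits \cite{LS}
and Gu\'edon \cite{Gue}.

Section \ref{s:frame} sets up the models and Section \ref{s:prior} the priors.
Contraction is treated in Section \ref{s:main} and credible bands in Section
\ref{s:band}. Section \ref{s:tools} isolates the two tools behind these results.
All proofs are in Section \ref{s:proofs}, with auxiliary lemmas in the Appendix.

\section{Statistical framework}\label{s:frame}

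Let $\X$ be the cube $[0,1]^d$ or the torus $\R^d/\mathbb Z^d$, with distance
$|x-y|$. The target is a function $\ws\in C(\X)$. We observe $n$ independent
variables with common law $P$ and empirical measure $P_n$. The prior is driven by
$W=\sigma_nW_0$, where $W_0$ is a centered Gaussian element of $C(\X)$ with
reproducing kernel Hilbert space $H$, and $\sigma_n>0$ is deterministic. We
consider two models.

\begin{description}
\item[(D)] \emph{Density estimation.} The $X_i$ have density $e^{\ws}$. The prior
on the log-density is the law of $w=W-\ln\int e^W$.
\item[(R)] \emph{Generalized regression.} The pairs $(X_i,Y_i)$ satisfy
$\E[Y|X]=b'(\ws(X))$ for a known convex function $b$, and $X$ has an unknown
density $p$. The prior is the law of $w=W$ and the log-likelihood is
$\sum_i\{Y_iw(X_i)-b(w(X_i))\}$. Classification corresponds to
$b(t)=\ln(1+e^t)$, and Poisson regression to $b(t)=e^t$.
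\end{description}
The posterior law of $w$ is denoted by $\Pi_n$.

The two models can be written in the same way. In (R), let $\bar\Pi$ be the law
of $W$ and put
\[
e=Y-b'(\ws(X)),\qquad \lambda_n=\frac1n\sum_i\delta_{X_i},\qquad
\nu_n=\frac1n\sum_ie_i\delta_{X_i}.
\]
In (D), let $\bar\Pi$ be the $\sigma$-finite law of $W+c$, where the constant $c$
follows Lebesgue measure. Put $b=\exp$, $p=1$, $\nu_n=P_n-P$, and let $\lambda_n$
be Lebesgue measure on $\X$. With
$\Phi(x,t)=b(\ws(x)+t)-b(\ws(x))-b'(\ws(x))t$, define the probability measure
\begin{equation}\label{mu}
\mu(dv)\propto\exp\Big\{n\nu_n(u)-n\int\Phi(x,u(x))\,\lambda_n(dx)\Big\}
\bar\Pi(dv),\qquad u=v-\ws .
\end{equation}
In (R) we have $\mu=\Pi_n$. In (D) the exponent is $nP_nv-n\int e^v$ up to a
constant. Change variables from $c$ to $T=\int e^{W+c}$. This shows that, for
$v\sim\mu$,
\begin{equation}\label{pois}
v-\ln T\sim\Pi_n\qquad\text{and}\qquad
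T=\int e^v\sim\mathrm{Gamma}(n,\text{rate }n).
\end{equation}
The exponent in \eqref{mu} is concave, and Gaussian and Lebesgue measures are
log-concave. Hence $\mu$ is log-concave in both models \cite{Bor}.

In (R), put $\Hs=H$ and $\En(v,v)=\Vert v\Vert_H^2$. In (D), put $\Hs=H+\R$ and
$\En(v,v)=\min\{\Vert v-c\Vert_H^2: v-c\in H\}$. The next section attaches to
$W_0$ an order $s>d/2$, and $\alpha=s-d/2$ is the \emph{regularity} of the prior.
We define the \emph{bandwidth} and the \emph{information measure} by
\[
h=(n\sigma_n^2)^{-1/(2s)},\qquad M_n=b''(\ws)\,\lambda_n ,
\]
and we equip $\Hs$ with
$\langle v,v'\rangle_n=h^{2s}\En(v,v')+M_n(vv')$. For a finite signed measure
$F$, let $GF\in\Hs$ solve $\langle GF,v\rangle_n=F(v)$ for all $v\in\Hs$.

Finally, let $\Gamma_n$ be the measure obtained from \eqref{mu} by replacing
$\int\Phi\,d\lambda_n$ with $M_n(u^2)/2$. By conjugacy, it is the law of $m+Z$,
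where
\[
m=G(\ws M_n+\nu_n)
\]
and $Z$ is centered Gaussian with Cameron--Martin space
$(\Hs,n\langle\cdot,\cdot\rangle_n)$. Thus $\var F(Z)=F(GF)/n$.

\section{Strongly localized priors}\label{s:prior}

\subsection{Definition}

For $h\in(0,1]$, let $K_h$ be the reproducing kernel of $\Hs$ for the inner
product $h^{2s}\En(v,v')+\int vv'$. We write
$K_hF(x)=\int K_h(x,y)F(dy)$ and identify a function $w$ with $w(y)dy$. The
operator $K_h$ maps the data to the posterior mean in the white noise model. The
prior is \emph{strongly localized} of order $s$ if the following holds.

\begin{description}
\item[(Asl)] There are $L>0$ and $\gamma\in(0,1]$ such that, for all
$h\in(0,1]$ and $x,x',y\in\X$,
\begin{align}
|K_h(x,y)|&\le Lh^{-d}(1+|x-y|/h)^{-d-\gamma},\label{K1}\\
|K_h(x,y)-K_h(x',y)|&\le Lh^{-d-\gamma}|x-x'|^\gamma.\label{K2}
\end{align}
Moreover $\sn{K_h1-1}\to0$ as $h\to0$.
\end{description}

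These bounds replace the conditions that \cite{NS} imposes on the sizes and the
overlaps of the basis functions. They imply $\sn{K_hw-w}\to0$ for every
$w\in C(\X)$.

\subsection{Examples}

We write $C^\beta$ for the H\"older class of order $\beta>0$. For integer
$\beta$, this means that the derivatives of order $\beta-1$ are Lipschitz.

\begin{description}
\item[(B)] \emph{Integrated Brownian motion.} Here $\X=[0,1]$ and $s\ge1$ is an
integer. The process $W_0$ is the $(s-1)$-fold primitive of a Brownian motion
plus $\sum_{j<s}z_jx^j/j!$, with independent standard normal $z_j$.
\item[(M)] \emph{Mat\'ern fields.} The covariance operator of $W_0$ is
$(1-\Delta)^{-s}$, with real $s>d/2$. The Laplacian acts on the torus, or on the
cube with Neumann conditions. In the second case, H\"older regularity refers to
the even periodic extension of a function.
\item[(W)] \emph{Wavelet series.} Let $V_0\subset V_1\subset\cdots$ be a
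periodized or boundary-corrected \cite{CDV} multiresolution analysis. We take
compactly supported, H\"older continuous wavelets with $S$ vanishing moments,
and $1\in V_0$. Then $W_0=\sum_{j\ge0}2^{-js}\sum_kz_{jk}\psi_{jk}$, where
$s>d/2$, the $z_{jk}$ are independent standard normal, and $(\psi_{jk})_k$ is an
orthonormal basis of $V_j\ominus V_{j-1}$, with $V_{-1}=\{0\}$.
\end{description}

\begin{prpstn}\label{p:ex}
In both models, the priors (B), (M) and (W) satisfy (Asl). Moreover
$\sn{K_hw-w}\le Lh^\beta\Vert w\Vert_{C^\beta}$, with $L$ independent of $h$ and
$w$, provided that $\beta\le s$ for (B), $\beta<2s$ for (M), and
$\beta<\min(2s,S)$ for (W).
\end{prpstn}

We call these values of $\beta$ \emph{admissible}. The value $\beta=\alpha$ is
always admissible, if $S>\alpha$ in (W).

\section{Posterior contraction}\label{s:main}

\subsection{Principles}

The usual way to linearize a likelihood is to convert an $L_2$ rate into a
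sup-norm bound. The conversion costs a factor $h^{-d/2}$. This is the loss seen
in \cite{GN11}, and it restricts the argument to $\alpha>d/2$.

We never use an $L_2$ rate. We first modify the likelihood outside a small
sup-norm ball around $\ws$, so that it is nearly quadratic everywhere. By strong
localization, the remainder acts as a contraction in sup-norm, and the modified
posterior is close to $\Gamma_n$. The true posterior is proportional to the
modified one on the ball, so it gives almost the same mass to this ball and to a
ball three times smaller. A log-concave measure can do so only if both balls
carry almost all of its mass.

\subsection{Assumptions and comments}

\noindent\textbf{Set of assumptions: (SA)}
\begin{description}
\item[(Asl)] The prior is strongly localized.
\item[(Ah)] There is $a>0$ such that $n^{-(1-a)/d}\le h\le n^{-a}$ for large $n$.
\item[(Ac)] The functions $\ws$ and $p$ are continuous, and $p>0$.
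\item[(An)] In (R), $b$ is of class $C^3$ with $b''>0$, and
$\E[\exp(|e|/A)\,|\,X]\le2$ for some $A>0$.
\end{description}

Assumption (Ah) holds when $\sigma_n=1$. Assumption (An) only asks that the mean
be correctly specified, so heteroscedastic noise is allowed. We put
\[
\Delta_n=\sn{K_h\ws-\ws},\qquad \varsigma_n=(nh^d)^{-1/2},\qquad
\varepsilon_n=\Delta_n+\varsigma_n\sqrt{\ln n}.
\]
Under (SA), $\varepsilon_n\to0$. Constants $L,C,c$ and thresholds $n_0$ depend
only on the objects in (SA), and may change from line to line.

\subsection{Statement of the theorems}

\begin{thrm}\label{t:rate}
Assume (SA). There are a constant $L$, a sequence $\theta_n\to0$ and events
$\Omega_n$ of probability at least $1-L/n$ such that, on $\Omega_n$ and for
$n\ge n_0$,
\[
\Pi_n\big(\sn{w-\ws}>L\varepsilon_n\big)\le2n^{-2}\qquad\text{and}\qquad
\Pi_n\big(\sn{w-\ws}<\varepsilon_n/L\big)\le\theta_n .
\]
\end{thrm}

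The same bounds follow for the density $e^w$ in (D) and for the regression
function $b'(w)$ in (R). The next result describes the posterior on a finer
scale.

\begin{thrm}\label{t:gauss}
Assume (SA). On $\Omega_n$ and for $n\ge n_0$, there is a coupling of
$w\sim\Pi_n$ and $m+Z\sim\Gamma_n$ such that, conditionally on the data,
\[
\E\sn{w-(m+Z)}\le L\big(\varepsilon_n^2+n^{-1/2}\big).
\]
In (R) the term $n^{-1/2}$ can be omitted.
\end{thrm}

Inserting the bound of Proposition \ref{p:ex} in Theorem \ref{t:rate} gives the
following rates.

\begin{crllr}\label{c:holder}
Consider one of the priors (B), (M), (W). Assume (Ac), (An) and
$\ws\in C^\beta$ for an admissible $\beta>0$.
\begin{enumerate}
\item If $\sigma_n$ is chosen so that $h=(\ln n/n)^{1/(2\beta+d)}$, the posterior
contracts in sup-norm at the rate $(\ln n/n)^{\beta/(2\beta+d)}$. For
$\beta=\alpha$, this choice is $\sigma_n=(\ln n)^{-1/2}$.
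\item If $\sigma_n=1$, it contracts at the rate
$n^{-\beta/(2\alpha+d)}+n^{-\alpha/(2\alpha+d)}\sqrt{\ln n}$. For
$\beta\ge\alpha$, this order is exact.
\end{enumerate}
\end{crllr}

The first rate is the minimax rate \cite{Sto}. The upper bounds are uniform over
H\"older balls, because their proof uses $\ws$ only through $\sn{\ws}$, its
modulus of continuity and $\Delta_n$. As an example, take a Brownian motion prior
on a log-density in $C^{1/2}$. The exact rate is $n^{-1/4}\sqrt{\ln n}$, and it
becomes $(\ln n/n)^{1/4}$ when the prior is divided by $\sqrt{\ln n}$.

We do not treat priors with a random scale, so Corollary \ref{c:holder} is not
adaptive. Nor do we treat squared exponential processes, or the restriction to a
cube of a stationary Mat\'ern field on $\R^d$.

\section{Credible bands}\label{s:band}

Fix a level $\ell\in(0,1)$. Let $\widehat w$ be the posterior mean of $w$, and
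let $R_n$ be the posterior $\ell$-quantile of $\sn{w-\widehat w}$. The credible
band is $\widehat w\pm R_n$.

\begin{thrm}\label{t:band}
Assume (SA) and $\Delta_n=o(\varsigma_n/\sqrt{\ln n})$. In (R), assume also that
$\var(Y|X)\le b''(\ws(X))$. Then
\[
\liminf_{n\to\infty}\Pb\big(\sn{\widehat w-\ws}\le R_n\big)\ge\ell ,
\]
and $L^{-1}\le R_n/(\varsigma_n\sqrt{\ln n})\le L$ with probability tending to
one.
\end{thrm}

The variance condition is an equality when the exponential family is correctly
specified. For the priors (B), (M), (W) with $\sigma_n=1$, the bias condition
holds as soon as $\ws\in C^\beta$ for an admissible $\beta>\alpha$.

\section{Sup-norm stability and comparison of balls}\label{s:tools}

\subsection{The linearized equations}

Let $I=b''(\ws)p$, which is continuous and positive. For $\eta\in(0,1)$,
partition $\X$ into congruent cubes $Q$ with diameter between $\eta h/2$ and
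$\eta h$. Consider the design condition
\begin{equation}\label{design}
\Big|M_n(Q)-\int_QI\Big|\le\eta|Q|\qquad\text{for every cube }Q .
\end{equation}
It is trivial in (D). Let $\mathcal T$ consist of $1$ and of a finite $\eta$-net
of the range of $I$. For $\tau\in\mathcal T$, put $K^\tau=K_{h\tau^{-1/(2s)}}$.
This is the reproducing kernel of $\tau^{-1}h^{2s}\En(v,v')+\int vv'$.

\begin{thrm}\label{t:lin}
Assume (SA). There are $\eta$ and $L$ such that the following holds for
$n\ge n_0$ under \eqref{design}. Let $w\in C(\X)$, let $F$ be a finite signed
measure, and put
\[
u=G(wM_n+F)-w,\qquad S_\tau=\tau^{-1}K^\tau F+K^\tau w-w .
\]
Then $L^{-1}\max_{\tau\in\mathcal T}\sn{S_\tau}\le\sn u\le
L\max_{\tau\in\mathcal T}\sn{S_\tau}$.
\end{thrm}

This is the counterpart of the inversion of the normal equations in the proof of
\cite[Theorem 5.1]{NS}. From now on, $\eta$ has the value given by Theorem
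\ref{t:lin}.

\subsection{Comparison of balls}

Write $\mathcal B(t)=\{v:\sn{v-\ws}\le t\}$. For a minimizer, the representation
formula of \cite{NS} turns a sup-norm bound into a comparison of two local
infima. For a log-concave measure, it is enough to compare two local masses.

\begin{prpstn}\label{p:balls}
Let $\mu$ be a log-concave probability measure on $C(\X)$. Suppose that
$\mu(\mathcal B(r))\ge(1-\theta)\mu(\mathcal B(3r))>0$ for some $r>0$ and
$\theta\le1/2$. Then, for all $t\ge1$,
\[
1-\mu(\mathcal B(tr))\le(2\theta)^{(t+1)/2}.
\]
\end{prpstn}

The hypothesis involves only the restriction of $\mu$ to $\mathcal B(3r)$, up to
a constant factor. No preliminary consistency and no bound on the normalizing
constant are needed.

\section{Proofs}\label{s:proofs}

We use without further comment the inequalities of Bernstein, Dudley, Sudakov
and Anderson, Gaussian concentration, and the almost sure uniform convergence of
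orthonormal expansions of Gaussian elements of $C(\X)$. See
\cite[Chapters 2 and 3]{GN16}.

\subsection{Proofs related to Section \ref{s:prior}}

\begin{proof}[Proof of Proposition \ref{p:ex}]
Put $\varpi_j=\min\{2^jh,(2^jh)^{-1}\}^{2s}$. Summing geometric series gives, for
$r\ge0$, $0<\gamma<2s-d$ and $0<\beta<2s$,
\begin{equation}\label{sums}
\begin{gathered}
\sum_{j\ge0}\frac{\varpi_j2^{jd}}{(1+2^jr)^{d+2s+1}}
\le\frac{Ch^{-d}}{(1+r/h)^{d+2s}},\\
\sum_{j\ge0}\varpi_j2^{j(d+\gamma)}\le Ch^{-d-\gamma},\qquad
\sum_{j\ge0}\varpi_j2^{-j\beta}\le Ch^\beta .
\end{gathered}
\end{equation}
For (W) and (M), constants are eigenfunctions of the covariance. Passing from (R)
to (D) then adds to $K_h$ a constant at most $h^{2s}$, which affects none of the
claims. So we treat these two priors in (R).

\emph{Prior (W).} Let $P_j$ be the orthogonal projector on $V_j$ and
$m_j=(1+(2^jh)^{2s})^{-1}$. Summation by parts gives
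\[
K_h=\sum_{j\ge0}(m_j-m_{j+1})P_j,\qquad 0\le m_j-m_{j+1}\le C\varpi_j .
\]
The kernel of $P_j$ is bounded by $C2^{jd}$ and vanishes for $|x-y|>C2^{-j}$. For
small $\gamma$, it is $\gamma$-H\"older with constant $C2^{j(d+\gamma)}$. Also
$\sn{w-P_jw}\le C2^{-j\beta}\Vert w\Vert_{C^\beta}$ for $\beta<S$. Since
\[
w-K_hw=(1-m_0)w+\sum_j(m_j-m_{j+1})(w-P_jw),
\]
all the claims follow from \eqref{sums}.

\emph{Prior (M).} On the torus, $K_h$ is the Fourier multiplier
$\chi(\xi)=(1+h^{2s}(1+|\xi|^2)^s)^{-1}$. Take a smooth dyadic partition of unity
$(\varphi_j)_{j\ge0}$, and $J$ with $2^{-J}\le h<2^{1-J}$. Write
\[
\chi=\sum_{j\le J}\varphi_j+\sum_{j\le J}(\chi-1)\varphi_j
+\sum_{j>J}\chi\varphi_j .
\]
The first sum is a fixed smooth cutoff dilated by $2^J$. Its kernel satisfies
\eqref{K1} and \eqref{K2}, and it approximates $w$ within
$Ch^\beta\Vert w\Vert_{C^\beta}$. The $j$-th term of the other two sums is
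supported in $\{|\xi|\le C2^j\}$, and its derivatives of order $k$ are bounded by
$C_k\varpi_j2^{-jk}$. Its kernel on $\R^d$ is therefore bounded by
$C\varpi_j2^{jd}(1+2^j|x|)^{-d-2s-1}$, with one more factor $2^j$ for the
gradient. For $j\ge1$ this term vanishes near the origin. So for every $j$ it
maps $w$ to a function bounded by
$C\varpi_j2^{-j\beta}\Vert w\Vert_{C^\beta}$. Periodization and \eqref{sums} give
the claims. The Neumann kernel is the sum of the $2^d$ reflections of the kernel
for the torus of side $2$, so it obeys the same bounds.

\emph{Prior (B).} Here $\Hs$ is the Sobolev space of order $s$ and
$\En(v,v)=\int(v^{(s)})^2+\sum_{j<s}v^{(j)}(0)^2$, see \cite{VZ}. The term $j=0$
is absent in (D). Write $[v,v']=h^{2s}\En(v,v')+\int vv'$ and $[v]=[v,v]^{1/2}$.
The interpolation inequalities on $[0,1]$ give
\begin{equation}\label{interp}
h^j\Vert v^{(j)}\Vert_2\le C[v]\quad(j\le s),\qquad
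h^{j+1/2}\sn{v^{(j)}}\le C[v]\quad(j<s).
\end{equation}
Fix $x$ and let $\omega(y)=\exp\{\kappa(1+(y-x)^2/h^2)^{1/2}\}$ with
$\kappa\in(0,1]$. By the Leibniz rule,
\[
(\omega^{\pm1}v)^{(j)}=\omega^{\pm1}\big(v^{(j)}+r_j^\pm\big),\qquad
|r_j^\pm|\le C\kappa\sum_{i<j}h^{i-j}|v^{(i)}| .
\]
With \eqref{interp}, this gives
$|[\omega v,\omega^{-1}v]-[v]^2|\le C\kappa[v]^2$. Fix $\kappa$ so that
$C\kappa\le1/2$. For $k=K_h(x,\cdot)$ and $v=\omega k$, we obtain
\[
\tfrac12[v]^2\le[\omega^2k,k]=\omega(x)v(x)\le Ch^{-1/2}[v].
\]
Hence $[v]\le Ch^{-1/2}$. Applying \eqref{interp} to $v$, and using
$\Vert\omega^{-1}\Vert_2\le Ch^{1/2}$, we get
\begin{gather*}
|k(y)|\le Ch^{-1}e^{-\kappa|x-y|/h},\qquad\Vert k'\Vert_2\le Ch^{-3/2},\\
\Vert k^{(s)}\Vert_1\le Ch^{-s},\qquad|k^{(j)}(0)|\le Ch^{-j-1}\quad(j<s).
\end{gather*}
The first two bounds and the symmetry of $K_h$ give \eqref{K1} and \eqref{K2}
with $\gamma=1/2$.

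Now let $\Vert w\Vert_{C^\beta}\le1$ with $\beta\le s$. Extension and
mollification give a smooth $w_h$ with $\sn{w-w_h}\le Ch^\beta$ and
$\sn{w_h^{(j)}}\le C\max(1,h^{\beta-j})$ for $j\le s$. The reproducing property
yields
\[
|w_h(x)-K_hw_h(x)|=h^{2s}|\En(w_h,k)|
\le Ch^\beta+C\sum_{j<s}h^{2s-j-1}\max(1,h^{\beta-j})\le Ch^\beta .
\]
Since $K_h$ is bounded on $C(\X)$ by \eqref{K1}, the bias bound follows. It
applies in particular to $w=1$.
\end{proof}

\subsection{Proofs related to Section \ref{s:tools}}

\begin{proof}[Proof of Theorem \ref{t:lin}]
In this proof $C$ does not depend on $\eta$. The function $g=u+w$ belongs to
$\Hs$ and satisfies $h^{2s}\En(g,v)+M_n(uv)=F(v)$ for all $v\in\Hs$. Take
$v=\tau^{-1}K^\tau(x,\cdot)$ and use the reproducing property. This gives
\begin{equation}\label{fixed}
u=S_\tau+R_\tau u,\qquad
R_\tau u(x)=\int K^\tau(x,y)u(y)\,\big\{dy-\tau^{-1}M_n(dy)\big\}.
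\end{equation}
Put $\bar K(x,y)=h^{-d}(1+|x-y|/h)^{-d-\gamma}$ and
$\bar K_\eta=\min(\bar K,\eta^\gamma h^{-d})$. By (Asl), $|K^\tau|\le C\bar K$,
and moving one argument of $K^\tau$ by at most $\eta h$ changes it by at most
$C\bar K_\eta$. Both $\bar K(x,\cdot)$ and $\bar K_\eta(x,\cdot)$ vary by a
bounded factor on each cube, and $M_n(Q)\le C|Q|$. So, with
$\gamma'=\gamma^2/(d+\gamma)$,
\begin{equation}\label{mass}
\int\bar K(x,y)\{dy+M_n(dy)\}\le C,\qquad
\int\bar K_\eta(x,y)\{dy+M_n(dy)\}\le C\eta^{\gamma'}.
\end{equation}
In particular $\sn{R_\tau u}\le C\sn u$, which proves the lower bound.

For the upper bound, put $S=\max_\tau\sn{S_\tau}$ and
$\osc(u)=\sup_{|x-x'|\le\eta h}|u(x)-u(x')|$. By \eqref{fixed} and \eqref{mass},
\begin{equation}\label{osc}
\osc(u)\le2S+C\eta^{\gamma'}\sn u .
\end{equation}
Fix $x$ and choose $\tau\in\mathcal T$ with $|\tau-I(x)|\le\eta$. In the integral
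defining $R_\tau u(x)$, replace $K^\tau(x,y)u(y)$ on each cube $Q$ by its value
at the center $y_Q$. By \eqref{mass}, the error is at most
$C\osc(u)+C\eta^{\gamma'}\sn u$. By \eqref{design}, the resulting sum is at most
\[
C\sn u\sum_Q\bar K(x,y_Q)|Q|\Big(2\eta+\sup_{y\in Q}|I(y)-I(x)|\Big)
\le(C\eta+o(1))\sn u .
\]
Here $o(1)$ is uniform in $x$, because $I$ is uniformly continuous and $h\to0$.
Combining this with \eqref{fixed} and \eqref{osc} gives
\[
\sn u\le CS+\big(C\eta^{\gamma'}+o(1)\big)\sn u .
\]
Choose $\eta$, and then $n_0$, so that the last factor is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:balls}]
Let $(x_i)$ be dense in $\X$. Apply Lemma \ref{l:guedon} to the law of
$(v(x_i)-\ws(x_i))_{i\le k}$ and to the cube $[-r,r]^k$, and let $k\to\infty$.
With $\mu_t=\mu(\mathcal B(tr))$, this gives
$1-\mu_t\le(1-\mu_1)^{(t+1)/2}$. For $t=3$, we get
\[
\mu_1(2-\mu_1)\le\mu_3\le\frac{\mu_1}{1-\theta}\le(1+2\theta)\mu_1 .
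\]
Since $\mu_1>0$, it follows that $1-\mu_1\le2\theta$.
\end{proof}

\subsection{Proofs related to Section \ref{s:main}}

Let $\Omega_n$ be the event of Lemma \ref{l:event}. In this subsection we work on
$\Omega_n$, with $n\ge n_0$, and conditionally on the data. For a random function
$\xi$, put $\tn\xi=(\E\sn\xi^q)^{1/q}$ with $q=\ln n$. By Markov's inequality,
$\sn\xi>e^k\tn\xi$ has probability at most $n^{-k}$.

\subsubsection{The Gaussian measure}

\begin{lmm}\label{l:gauss}
For all $\phi\in C(\X)$ and $x,x'\in\X$,
\begin{gather}
\sn{G(\phi M_n)}\le C_1\sn\phi,\label{G1}\\
\sn{G\delta_x}\le Ch^{-d},\qquad
\sn{G(\delta_x-\delta_{x'})}\le Ch^{-d-\gamma}|x-x'|^\gamma,\label{G2}\\
\sn{m-\ws-G\nu_n}\le C\Delta_n,\qquad\sn{m-\ws}\le C\varepsilon_n,\label{G3}\\
\Delta_n\le C\sn{m-\ws}+C\varsigma_n\sqrt{\ln n},\label{G4}\\
c\varsigma_n^2\le\var Z(x)\le C\varsigma_n^2,\qquad
\tn Z\le C\varsigma_n\sqrt{\ln n},\qquad
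\Pb\big(\sn Z\le c\varsigma_n\sqrt{\ln n}\big)\le n^{-c}.\label{G5}
\end{gather}
The bounds \eqref{G1}, \eqref{G2} and \eqref{G5} need only \eqref{design}.
\end{lmm}

\begin{proof}
Theorem \ref{t:lin} with $w=0$, together with \eqref{mass} and (Asl), gives
\eqref{G1} and \eqref{G2}.

The function $g=K_h\ws$ satisfies $h^{2s}\En(g,v)+\int(g-\ws)v=0$ on $\Hs$.
Taking $v=K^\tau(x,\cdot)$ gives
\[
K^\tau\ws-\ws=(g-\ws)-(1-\tau^{-1})K^\tau(g-\ws).
\]
So $\sn{K^\tau\ws-\ws}\le C\Delta_n$. Theorem \ref{t:lin} with $w=\ws$, and with
$F=0$ or $F=\nu_n$, now gives \eqref{G3}, in view of \eqref{noise}. Its lower
bound, with $\tau=1$, gives \eqref{G4}.

By \eqref{G2}, $\var Z(x)\le C\varsigma_n^2$ and
$\var(Z(x)-Z(x'))\le C\varsigma_n^2(|x-x'|/h)^\gamma$. Dudley's inequality and
Gaussian concentration give the bound on $\tn Z$.

It remains to prove the lower bounds. By (Asl), the integral of $K_h(x,\cdot)$
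over the ball of center $x$ and radius $Ch$ is at least $1/2$. Hence
$K_h(x,x)\ge\int K_h(x,y)^2dy\ge ch^{-d}$. If $|x-x'|\ge C'h$ with $C'$ large,
then $v=K_h(x,\cdot)-K_h(x',\cdot)$ satisfies $v(x)-v(x')\ge ch^{-d}$, by
\eqref{K1}. It also satisfies $\langle v,v\rangle_n\le Ch^{-d}$, by \eqref{K1}
and \eqref{mass}. Therefore
\[
\var(Z(x)-Z(x'))\ge\frac{(v(x)-v(x'))^2}{n\langle v,v\rangle_n}
\ge c\varsigma_n^2 .
\]
The same computation with $v=K_h(x,\cdot)$ gives
$\var Z(x)\ge c\varsigma_n^2$. There are at least $ch^{-d}\ge cn^{ad}$ points at
mutual distance $C'h$ or more. So Sudakov's inequality gives
$\E\sn Z\ge c\varsigma_n\sqrt{\ln n}$, and Gaussian concentration concludes.
\end{proof}

\subsubsection{The modified posterior}

For $\delta\in(0,1]$, let $[t]_\delta$ be the projection of $t$ on
$[-\delta,\delta]$. Define $\Psi$ by $\Psi(x,0)=\Psi'(x,0)=0$ and
\[
\Psi''(x,t)=\frac{b''(\ws(x)+[t]_\delta)}{b''(\ws(x))}-1 ,
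\]
where primes denote derivatives in $t$. Then $|\Psi''|\le C_0\delta$ and
$|\Psi'(x,t)|\le C_0\delta|t|$. Put
\[
U(v)=n\int\Psi(x,v(x)-\ws(x))\,M_n(dx),\qquad
\tilde\mu(dv)\propto e^{-U(v)}\Gamma_n(dv).
\]
For $|t|\le\delta$ we have $\Phi(x,t)=b''(\ws(x))\{t^2/2+\Psi(x,t)\}$. Hence $\mu$
and $\tilde\mu$ are equivalent, and they are proportional on
$\mathcal B(\delta)$.

\begin{lmm}\label{l:couple}
There are $\delta_0$ and $C_2$ such that, for every $\delta\le\delta_0$, there is
a coupling of $\tilde v\sim\tilde\mu$ and $m+Z\sim\Gamma_n$ with
\[
\tn{\tilde v-m-Z}\le C_2\delta\varepsilon_n\qquad\text{and}\qquad
\tn{\tilde v-\ws}\le C_2\varepsilon_n .
\]
\end{lmm}

\begin{proof}
Choose $\delta_0\le1$ such that $C_0\delta_0\le1/8$ and $2C_1C_0\delta_0\le1/2$.
Let $(g_k)$ be an orthonormal basis of $(\Hs,n\langle\cdot,\cdot\rangle_n)$. For
$z\in\R^N$, put
\[
Z_N(z)=\sum_{k\le N}z_kg_k,\qquad U_N(z)=U(m+Z_N(z)),\qquad
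G_N\phi=n\sum_{k\le N}M_n(\phi g_k)\,g_k .
\]
The series $\sum_kg_k(x)g_k(y)$ converges to the continuous covariance of $Z$.
The convergence is uniform, by Dini's theorem and the Cauchy--Schwarz inequality.
So $G_N$ tends to $\phi\mapsto G(\phi M_n)$ in operator norm on $C(\X)$. By
\eqref{G1}, $\Vert G_N\Vert\le2C_1$ for large $N$. Since
$Z_N(\nabla U_N(z))=G_N\Psi'(\cdot,m+Z_N(z)-\ws)$, we obtain
\begin{equation}\label{contract}
\sn{Z_N(\nabla U_N(z))}\le2C_1C_0\delta\,\sn{m+Z_N(z)-\ws}.
\end{equation}

We have $nM_n(Z_N(z)^2)\le|z|^2$, so the Hessian of $U_N$ has norm at most $1/8$.
The Langevin equation
\[
d\zeta_t=-\big(\zeta_t+\nabla U_N(\zeta_t)\big)dt+\sqrt2\,dB_t
\]
therefore has a stationary solution on $\R$. Its marginal density is proportional
to $\exp(-|z|^2/2-U_N(z))$ and has Gaussian tails. By variation of constants,
\[
\zeta_0=z-\int_{-\infty}^0e^t\nabla U_N(\zeta_t)\,dt,\qquad
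z=\sqrt2\int_{-\infty}^0e^tdB_t\sim\mathcal N(0,\mathrm{Id}).
\]
Put $D=\tn{Z_N(\zeta_0)-Z_N(z)}$, which is finite. Minkowski's inequality,
stationarity and \eqref{contract} give
\[
D\le2C_1C_0\delta\,\tn{m+Z_N(\zeta_0)-\ws}
\le2C_1C_0\delta\,\big(D+\sn{m-\ws}+\tn{Z_N(z)}\big).
\]
By conditional Jensen, $\tn{Z_N(z)}\le\tn Z$. So \eqref{G3} and \eqref{G5} give
$D\le C\delta\varepsilon_n$, uniformly in large $N$.

We now let $N\to\infty$, with $n$ fixed. Realize $Z$ as the almost sure uniform
limit of partial sums $Z_N=\sum_{k\le N}z_kg_k$. Then
$e^{-U(m+Z_N)}\to e^{-U(m+Z)}$ almost surely. This sequence is bounded in $L_2$.
Indeed,
\[
-2U(m+Z_N)\le\tfrac14nM_n((m-\ws)^2)+\tfrac14nM_n(Z_N^2),
\]
and $\E\exp\{nM_n(Z_N^2)/4\}\le\E\exp\{nM_n(Z^2)/4\}$ by conditional Jensen. The
last expectation is finite, because the Gaussian quadratic form $nM_n(Z^2)$ has
finite trace and eigenvalues at most one. Hence the law of $m+Z_N(\zeta_0)$
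converges weakly to $\tilde\mu$, and that of $m+Z_N(z)$ to $\Gamma_n$. The pairs
are tight, and any limit point is a coupling that satisfies the first bound. The
second bound follows from the first, \eqref{G3} and \eqref{G5}.
\end{proof}

\subsubsection{Proofs of Theorems \ref{t:rate} and \ref{t:gauss}}

Take $r=e^2C_2\varepsilon_n$ and $\delta=3r$. Then $\delta\le\delta_0$ for large
$n$. By Lemma \ref{l:couple}, $\tilde\mu(\mathcal B(r))\ge1-n^{-2}$. In
particular $\mu(\mathcal B(r))>0$, and by proportionality
\[
\frac{\mu(\mathcal B(r))}{\mu(\mathcal B(3r))}
=\frac{\tilde\mu(\mathcal B(r))}{\tilde\mu(\mathcal B(3r))}\ge1-n^{-2}.
\]
Proposition \ref{p:balls} yields
\begin{equation}\label{tail}
\mu\big(\sn{v-\ws}>tr\big)\le(2n^{-2})^{(t+1)/2},\qquad t\ge1 .
\end{equation}
In (D), $|\ln\int e^v|\le\sn{v-\ws}$. So \eqref{pois} and \eqref{tail} prove the
upper bound of Theorem \ref{t:rate} in both models.

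The measures $\mu$ and $\tilde\mu$ have the same conditional law on
$\mathcal B(\delta)$. Their total variation distance is thus at most $3n^{-2}$.
Extend the coupling of Lemma \ref{l:couple} by a variable $v\sim\mu$ with
$\Pb(v\ne\tilde v)\le3n^{-2}$. By \eqref{tail} and Lemma \ref{l:couple}, both
$\sn{v-\ws}$ and $\sn{\tilde v-\ws}$ have $L_2$ norm at most $C\varepsilon_n$.
By the Cauchy--Schwarz inequality,
\[
\E\sn{v-m-Z}\le C\varepsilon_n/n+C_2\delta\varepsilon_n\le C\varepsilon_n^2 .
\]
In (D), \eqref{pois} gives $\E|\ln T|\le Cn^{-1/2}$. This proves Theorem
\ref{t:gauss}.

For the lower bound, put $V=\sn{m+Z-\ws}$. By Anderson's inequality and
\eqref{G5}, with probability at least $1-n^{-c}-n^{-1}$,
\[
V\ge c\varsigma_n\sqrt{\ln n}\qquad\text{and}\qquad
\sn Z\le C\varsigma_n\sqrt{\ln n}.
\]
On this event, \eqref{G4} gives $\Delta_n\le CV+C\varsigma_n\sqrt{\ln n}\le CV$.
So $V\ge c\varepsilon_n$. Since
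$\varepsilon_n^2+n^{-1/2}=o(\varepsilon_n)$, Theorem \ref{t:gauss} and Markov's
inequality transfer this bound to $\Pi_n$. \qed

\subsection{Proofs related to Section \ref{s:band}}

\begin{proof}[Proof of Theorem \ref{t:band}]
By (Ah) and the bias condition, there is a sequence
$\varrho_n=o(\varsigma_n/\sqrt{\ln n})$ such that
\[
\Delta_n+\varepsilon_n^2+n^{-1/2}+\varsigma_n(\ln n)^{-3/2}=o(\varrho_n).
\]
On $\Omega_n$, Theorem \ref{t:gauss} gives $\sn{\widehat w-m}=o(\varrho_n)$. It
also shows that $\sn{w-\widehat w}$ and $\sn Z$ differ by at most $\varrho_n$,
with conditional probability $1-o(1)$. With \eqref{G5}, this gives the order of
$R_n$.

Fix $\ell'\in(0,\ell)$ and let $t_n$ be the $\ell'$-quantile of $\sn Z$. It
depends only on $M_n$. Put $S=G\nu_n$. By the previous paragraph and \eqref{G3},
on $\Omega_n$ and for large $n$,
\[
R_n\ge t_n-\varrho_n\qquad\text{and}\qquad
\sn{\widehat w-\ws}\le\sn S+\varrho_n .
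\]
It is therefore enough to prove that
$\Pb(\sn S\le t_n-2\varrho_n)\ge\ell'-o(1)$. In (R) we condition on a design that
satisfies \eqref{design}. In (D) the operator $G$ is deterministic.

We have $S(x)=\nu_n(G\delta_x)$. By \eqref{G2}, there is a deterministic net
$x_1,\ldots,x_J$, with $J\le n^C$, such that
$\sn S\le\max_j|S(x_j)|+\varrho_n$ whenever $|\nu_n|(\X)\le n$. The last event has
probability $1-o(1)$.

Write $S(x_j)=n^{-1}\sum_i\xi_{ij}$. Here $\xi_{ij}=e_iG\delta_{x_j}(X_i)$ in
(R), and $\xi_{ij}=G\delta_{x_j}(X_i)-P(G\delta_{x_j})$ in (D). The vectors
$(\xi_{ij})_j$ are independent and centered. For every combination $F$ of the
$\delta_{x_j}$, the variance condition gives
\begin{equation}\label{order}
\var F(S)\le\frac{M_n((GF)^2)}n\le\frac{\langle GF,GF\rangle_n}n=\var F(Z).
\end{equation}
Moreover $\sn{G\delta_x}\le Ch^{-d}$ and
$M_n((G\delta_x)^2)\le G\delta_x(x)\le Ch^{-d}$. Hence
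$n^{-1}\sum_i\E|\xi_{ij}|^k\le Ch^{-d(k-1)}$ for $k=3,4$, and
$\E\exp(ch^d|\xi_{ij}|)\le2$.

To bound the variances from below, we add a small Gaussian term. Let
$Z_1',\ldots,Z_n'$ be copies of $Z$, independent of each other and of the noise.
Put $Z'=n^{-1/2}\sum_iZ_i'$ and $\kappa=(\ln n)^{-2}$. The variables
\[
\Xi_{ij}=\kappa^{-1}h^{d/2}\xi_{ij}+\varsigma_n^{-1}Z_i'(x_j)
\]
satisfy $n^{-1/2}\sum_i\Xi_{ij}=(S+\kappa Z')(x_j)/(\kappa\varsigma_n)$. By
\eqref{G5} and the bounds above, they meet the conditions of Lemma \ref{l:clt}
with $D_n=C\kappa^{-3}h^{-d/2}$. The error in that lemma tends to zero, by (Ah).
By \eqref{order}, the approximating Gaussian vector for $S+\kappa Z'$ has
covariance at most $(1+\kappa)^2$ times that of $(Z(x_j))_j$. Anderson's
inequality then gives, uniformly in $t$,
\[
\Pb\Big(\max_j|(S+\kappa Z')(x_j)|\le t\Big)
\ge\Pb\Big((1+\kappa)\max_j|Z(x_j)|\le t\Big)-o(1).
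\]
By \eqref{G5}, $\kappa\sn Z$ and $\kappa\sn{Z'}$ are at most $\varrho_n$ with
probability $1-o(1)$. Collecting the errors, we find
\[
\Pb\big(\sn S\le t_n-2\varrho_n\big)
\ge\Pb\Big(\max_j|Z(x_j)|\le t_n-5\varrho_n\Big)-o(1).
\]
By the second part of Lemma \ref{l:clt}, removing $5\varrho_n$ changes the
right-hand side by at most $C\varrho_n\sqrt{\ln n}/\varsigma_n=o(1)$. The result
is at least $\Pb(\sn Z\le t_n)-o(1)\ge\ell'-o(1)$. Let $\ell'$ increase to
$\ell$.
\end{proof}

\appendix
\section{Auxiliary lemmas}

\begin{lmm}\label{l:event}
Assume (SA). There is an event $\Omega_n$ of probability at least $1-C/n$ on
which \eqref{design} holds and
\begin{equation}\label{noise}
\max_{\tau\in\mathcal T}\sn{K^\tau\nu_n}\le C\varsigma_n\sqrt{\ln n}.
\end{equation}
\end{lmm}

\begin{proof}
In (R), Bernstein's inequality shows that \eqref{design} fails for a given cube
with probability at most $2\exp(-cnh^d)\le2\exp(-cn^a)$. There are at most $Cn$
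cubes.

For fixed $x$ and $\tau$, $K^\tau\nu_n(x)$ is an average of $n$ independent
centered variables. By \eqref{K1} and (An), their $k$-th absolute moments are at
most $k!\,C^kh^{-d(k-1)}$ for $k\ge2$. So for every $k_0$, Bernstein's inequality
gives $|K^\tau\nu_n(x)|\le C_{k_0}\varsigma_n\sqrt{\ln n}$ with probability at
least $1-n^{-k_0}$. By Markov's inequality, $|\nu_n|(\X)\le n$ with probability
at least $1-C/n$. On that event, \eqref{K2} reduces the supremum over $x$ to a
net of cardinality $n^C$, up to an error $1/n$. A union bound concludes.
\end{proof}

\begin{lmm}[\cite{LS,Gue}]\label{l:guedon}
Let $\mu$ be a log-concave probability measure on $\R^k$ and let $A$ be a convex
body symmetric about the origin. Then $1-\mu(tA)\le(1-\mu(A))^{(t+1)/2}$ for all
$t\ge1$.
\end{lmm}

\begin{lmm}[{\cite[Proposition 2.1 and Lemma A.1]{CCK}}]\label{l:clt}
Let $J\ge3$, $c_0>0$ and $D_n\ge1$. The constant $C$ below depends only on $c_0$.
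\begin{enumerate}
\item Let $\Xi_1,\ldots,\Xi_n$ be independent centered vectors in $\R^J$. Suppose
that, for all $i$ and $j$ and for $k=1,2$,
\[
\frac1n\sum_i\E\Xi_{ij}^2\ge c_0,\qquad
\frac1n\sum_i\E|\Xi_{ij}|^{2+k}\le D_n^k,\qquad
\E\exp(|\Xi_{ij}|/D_n)\le2 .
\]
Then $n^{-1/2}\sum_i\Xi_i$ and the centered Gaussian vector with the same
covariance give to every rectangle probabilities that differ by at most
$C(D_n^2\ln^7(Jn)/n)^{1/6}$.
\item (Nazarov's inequality.) If $N$ is a centered Gaussian vector in $\R^J$
whose coordinates have variance at least $c_0$, then
$\Pb(t<\max_j|N_j|\le t+r)\le Cr\sqrt{\ln J}$ for all $t\in\R$ and $r>0$.
\end{enumerate}
\end{lmm}

\end{document}
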